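# Online Edge Coloring: The High-Degree Case with Deletions

Claude

*Autonomous unpublished manuscript*

## Abstract

In online edge coloring, the edges of a graph of maximum degree $\Delta$ arrive one at a time, and each must receive a permanent color. The greedy algorithm uses $2\Delta-1$ colors, and it is now known that $(1+o(1))\Delta$ colors suffice when $\Delta=\omega(\log n)$. If edges can also be *deleted*, then no deterministic algorithm beats greedy, and the known randomized algorithms that use $(1+\epsilon)\Delta$ colors all recolor edges.

We show that recoloring is unnecessary. We give a randomized algorithm that never changes the color of an edge and that, on any oblivious sequence of $T$ insertions and deletions, uses $\Delta+O(\Delta^{0.99}\log^{0.01}T)$ colors with high probability. On sequences of polynomial length, this is $(1+o(1))\Delta$ whenever $\Delta=\omega(\log n)$. The result extends to multigraphs of moderate multiplicity, and hence to routing in Clos networks.

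Our approach comes from Bansal and Kuszmaul's work on balanced allocations with deletions. Each vertex modulates its probabilities so that, in expectation, it plays a variant of their stone game, whatever its neighbors do.

## 1 Introduction

Edge coloring models the assignment of pairwise connections to channels, where connections that share an endpoint need different channels. A simple graph of maximum degree $\Delta$ needs at least $\Delta$ colors, and Vizing's theorem says that $\Delta+1$ are enough. The Greedy algorithm, which gives each edge the smallest available color, uses at most $2\Delta-1$.

**Beating Greedy online.** In 1992, Bar-Noy, Motwani and Naor [BMN92] proved that Greedy is an optimal online algorithm when $\Delta$ is small. They conjectured that randomization achieves $(1+o(1))\Delta$ colors on $n$-vertex graphs with $\Delta=\omega(\log n)$. After a long line of partial results (e.g., [CPW19, KLSST22]), the conjecture was proved by Blikstad, Svensson, Vintan and Wajc [BSVW24]. They later made the result deterministic, and lowered the randomized threshold to $\omega(\sqrt{\log n})$ [BSVW25]. In all of this work, edges never leave.

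**The dynamic setting.** A second line of work allows deletions, but also lets the algorithm recolor edges. The number of recolorings per update is called the *recourse*. Against an oblivious adversary, $(1+\epsilon)\Delta$ colors can be maintained with expected recourse $\mathrm{poly}(1/\epsilon)$ when $\Delta$ is large [BGW21], and even with that update time [BCPS24]. Ghaffari and Peng [GP26] recently obtained such bounds for all $\Delta\ge\tilde\Theta(\epsilon^{-2})$. Kaplan, Naori and Sadeh [KNS26] ask how the recourse must depend on the number of extra colors. For forests they achieve expected recourse $O(1/\epsilon)$.

**Are deletions compatible with permanent colors?** The model with deletions and no recoloring is older than either of these. It describes routing in a three-stage Clos network [Clo53], where calls come and go, colors are middle switches, and a call in progress cannot be moved. Clos's bound of $2\Delta-1$ middle switches is the Greedy bound.

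Deterministic algorithms cannot improve on it [TWH01], even on $O(\Delta^2)$ vertices [HRWW02]. In fact, they need $\Omega(1)$ amortized recourse to save a single color [KNS26]. The randomized case has remained open. To our knowledge, no algorithm was known that uses $(2-\Omega(1))\Delta$ colors on general graphs without recoloring.

### 1.1 Results for Oblivious Adversaries

We show that the Bar-Noy–Motwani–Naor conjecture remains true in the presence of deletions.

**Theorem 1.** *There is a randomized online algorithm that, given $\Delta$ and $T$, maintains a proper edge coloring without ever recoloring an edge, and has the following guarantee. On any oblivious sequence of at most $T$ insertions and deletions that keeps the graph simple and of maximum degree at most $\Delta$, it uses*
$$\Delta+O\big(\Delta^{0.99}\log^{0.01}T\big)$$
*colors in total, with high probability in $T$.*

Thus, for $T=\mathrm{poly}(n)$ and $\Delta\ge\mathrm{poly}(1/\epsilon)\log n$, the recourse needed for $(1+\epsilon)\Delta$ colors is zero. We have not optimized the exponent.

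**The ModulatedMatch algorithm.** Bansal and Kuszmaul [BK22] showed that an oblivious adversary can use deletions to amplify the biases of a load-balancing rule. Their remedy is to tune the rule until it coincides with a *stone game*. In this game, an insertion draws a random stone from a bag that has some spare stones, and a deletion puts that stone back. The contents of the bag are always a uniformly random subset, so the adversary has nothing to amplify.

At a single vertex, edge coloring is such a game, with colors as stones. The difficulty is that an edge must draw the *same* stone from two bags. This correlates the bags, and the correlations can feed into one another over many generations of edges.

We treat one color at a time. Each endpoint of a new edge computes a weight, and the edge is selected with probability proportional to the product of the two weights. The weights obey a linear recurrence with two properties:

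1. Each weight is *exactly* $1$ plus a martingale that is driven only by coin flips at its own vertex.
2. Each weight stays close to an ideal value, provided that the neighbors' weights average out.

The first property holds even if the neighbors are far from their ideal values, and it implies the averaging that the second one needs. So errors do not compound. Both properties come from reading the recurrence as the motion of one stone in a *leaky* stone game.

**Generalizations.** Section 5 extends Theorem 1 to multigraphs. It also handles sequences of unbounded length, with $1/\mathrm{poly}(n)$ amortized recourse.

### 1.2 An Impossibility Result for Very Long Sequences

By [HRWW02], Theorem 1 fails against an adaptive adversary. In Section 4 we observe that some dependence on $T$ is also necessary: an oblivious adversary can force $2\Delta-1$ colors within $2^{O(\Delta^2\log\Delta)}$ updates.

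### 1.3 Other Related Work

The idea of matching an edge according to a product of execution-dependent martingale weights is due to [BSVW24]. Their weights are products over the past edges at a vertex. Our contribution is a family of weights that remains bounded and unbiased under deletions, together with its analysis. The reduction from coloring to matching in Section 3 follows Cohen, Peng and Wajc [CPW19]. The total-variation estimate in Lemma 5 is in the spirit of Chazelle's energy bounds for averaging systems [Cha11].

Without deletions, the algorithms of [BSVW24, BSVW25] have smaller lower-order terms than ours. We also do not compete with [BCPS24, GP26] on speed, since an insertion costs us $O(\Delta^2)$ arithmetic operations on reals. For dynamic algorithms that recolor along chains of edges, see [DHZ19, Chr23, SK26].

### 1.4 Preliminaries

The graph is initially empty. The adversary fixes a sequence of at most $T$ updates in advance, where $T\ge3$. Except in Section 5, the graph is simple at all times. A pair of vertices may be joined many times over the sequence, and each insertion counts as a new edge. An event holds *with high probability* (w.h.p.) in $T$ if it fails with probability at most $T^{-\lambda}$, for a constant $\lambda$ of our choice.

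We write $a<e$ if edge $a$ is inserted before edge $e$. For an endpoint $u$ of $e$, let $S_u(e)$ be the set of edges at $u$ that are present just before $e$ is inserted. These sets are not random. The *rank* of a present edge at $u$ is its position among the present edges at $u$, oldest first. Random variables $J_a$ indexed by edges are *predictable* if each $J_a$ is determined by the coins of the edges inserted before $a$.

## 2 ModulatedMatch: Handling a Single Color

In this section we maintain one color class. An edge may join the matching only when it is inserted, and it then stays until it is deleted. The section proves the following.

**Theorem 2.** *Let $\epsilon>0$ be at most a sufficiently small absolute constant, and let $\Delta\ge\epsilon^{-99}\ln T$ be real. On any oblivious sequence of at most $T$ updates with maximum degree at most $\Delta$, ModulatedMatch matches each edge with probability at least $(1-6\epsilon)/\Delta$.*

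### 2.1 The Algorithm

Set $p=(1-\epsilon)/\Delta$ and $K=2/\epsilon$. For integers $0\le i\le\Delta$, define
$$h_i=(1-\epsilon)(1-\epsilon p)^{-i},\qquad f_i=(1-h_i)/\epsilon .$$
Then $f_0=1$, and
$$h_i-h_{i-1}=\epsilon p h_i,\qquad f_{i-1}-f_i=ph_i,\qquad h_i=1-\epsilon f_i. \tag{1}$$
Since $(1-\epsilon p)^i\ge1-\epsilon$, we have $h_i\le1$. Hence $1\ge f_i\ge1-pi\ge\epsilon$.

Each edge $e$ receives a probability $P_e$, a coin $X_e\in\{0,1\}$, and a weight $z_{u,e}$ for each endpoint $u$. Write $D_e=X_e-P_e$. We call $e$ *marked* if $X_e=1$. A vertex is *busy* if one of its present edges is marked, and *free* otherwise.

> **Algorithm 1: ModulatedMatch, on inserting an edge $e$.**
>
> 1. For each endpoint $u$, list $S_u(e)$ as $e_1<\dots<e_d$. Let $j$ be the index of the first marked edge in the list, or $j=d$ if there is none. Compute $z_{u,e}$ from
> $$f_d\,z_{u,e}+p\sum_{i=1}^d h_i\,z_{u,e_i}=1-\sum_{i=1}^{j}h_i\,D_{e_i}. \tag{2}$$
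> 2. With $e=\{u,v\}$, set $P_e=p\,[z_{u,e}]\,[z_{v,e}]$, where $[x]$ is the point of $[0,K]$ closest to $x$.
> 3. Set $X_e=1$ with probability $P_e$, and $X_e=0$ otherwise.
> 4. Match $e$ if $X_e=1$ and both endpoints were free before the insertion.
>
> A deletion discards the edge and its stored numbers.

The algorithm is well defined because $P_e\le K^2/\Delta<1$. The matched edges that are present always form a matching. Whenever $u$ and $e$ are clear from context, we use $d$, $j$ and $e_1,\dots,e_d$ as in Step 1.

To explain (2), define the *ideal weight*
$$z^*_{u,e}=\begin{cases}1/f_d&\text{if $u$ is free just before $e$ is inserted,}\\ \epsilon&\text{otherwise.}\end{cases}$$
One should think of $f_d$ as roughly the probability that $u$ is free. A busy vertex gets weight $\epsilon$ rather than $0$. This wastes a few marks, but it leaves room for the true weight to fluctuate without becoming negative. The next lemma identifies what causes those fluctuations.

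**Lemma 3.** *Fix a vertex $u$, and let $x_e=z_{u,e}-z^*_{u,e}$. For every edge $e$ at $u$,*
$$f_d\,x_e+p\sum_{i>j}h_i\,x_{e_i}=\sum_{i\le j}h_i\,\big(P_{e_i}-p\,z_{u,e_i}\big).$$

*Proof.* Rearranging (2) gives
$$f_d z_{u,e}+p\sum_{i>j}h_i z_{u,e_i}=\Big(1-\sum_{i\le j}h_iX_{e_i}\Big)+\sum_{i\le j}h_i(P_{e_i}-pz_{u,e_i}).$$
It suffices to show that the first bracket equals $f_dz^*_{u,e}+p\sum_{i>j}h_iz^*_{u,e_i}$.

If $u$ is free, then $j=d$ and both quantities are $1$. If $u$ is busy, then by (1) the bracket is
$$1-h_j=\epsilon f_j=\epsilon\Big(f_d+p\sum_{i>j}h_i\Big).$$
The edge $e$ and all $e_i$ with $i>j$ were inserted while the marked edge $e_j$ was present, so their ideal weights are all $\epsilon$. ∎

### 2.2 Analysis

Throughout, let $A=\epsilon^{-5}$ and $B=1+K^2$. We first show that the linear systems in (2) and Lemma 3 magnify their right-hand sides by at most $A$, however long the sequence is. We then show that the right-hand side in Lemma 3 is small.

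#### 2.2.1 The leaky stone game

Fix a vertex $u$. A *cut* assigns to each edge $e$ at $u$ an integer $0\le j(e)\le|S_u(e)|$, subject to one condition. If $a$ is among the $j(e)$ oldest edges of $S_u(e)$, and $a\in S_u(e')$ for a later edge $e'$, then $a$ is among the $j(e')$ oldest edges of $S_u(e')$.

We will use two cuts. One is $j\equiv0$. The other is the index $j$ from Step 1, for any fixed outcome of the coins. This is a cut because, once no marked edge older than $a$ is present at $u$, there never is one again.

Given a cut, the *leaky stone game* follows a single stone, which lies either in a bag or on a present edge at $u$. It starts in the bag. The updates at $u$ generate the following steps.

- **Retire.** Just before $e$ is inserted, the $j(e)$ oldest present edges become *retired*. If the stone is on one of them, it returns to the bag.
- **Insert.** Suppose $e$ is inserted while $d$ edges are present. If the stone is in the bag, it moves onto $e$ with probability $\pi_e=ph_{d+1}/f_d=1-f_{d+1}/f_d$.
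- **Delete.** If the stone is on the deleted edge, it returns to the bag. If it is on an edge younger than the deleted one, it *leaks* back to the bag with probability $\epsilon p$.

A present edge that is not retired is *live*. The stone never rests on a retired edge. By the cut condition, the live edges just before the Insert step for $e$ are exactly the $e_i$ with $i>j(e)$. In particular, live edges are always younger than retired ones.

The purpose of the leak is to keep the stone likely to be in the bag, for every cut.

**Lemma 4.** *At all times, the stone is in the bag with probability at least $\epsilon^2$.*

*Proof.* Let $F$ be this probability and $d$ the current degree. We prove by induction that $F\ge\epsilon f_d$, and that a live edge of rank $i$ holds the stone with probability at least $\epsilon ph_i$. This holds initially, and Retire steps preserve it. An Insert step multiplies $F$ by $f_{d+1}/f_d$ and gives the new edge probability $F\pi_e\ge\epsilon ph_{d+1}$.

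Now delete the edge of rank $k$. Each younger live edge drops by one rank, and its probability is multiplied by $1-\epsilon p=h_{i-1}/h_i$, as required. It remains to show that the new bag probability is at least $\epsilon f_{d-1}=\epsilon f_d+\epsilon ph_d$.

If the deleted edge is live, then so are all younger edges. By (1), the bag gains at least
$$\epsilon ph_k+\epsilon p\sum_{i=k+1}^d\epsilon ph_i=\epsilon ph_d .$$
If the deleted edge is retired, then every live edge leaks. The new bag probability is
$$F+\epsilon p(1-F)\ \ge\ \epsilon f_d+\epsilon p(1-\epsilon f_d)=\epsilon f_d+\epsilon ph_d. \qquad∎$$

**Lemma 5 (Stability).** *Fix a vertex $u$ and a cut. Suppose real numbers $x_e,y_e$, indexed by the edges at $u$, satisfy*
$$f_d\,x_e+p\sum_{i>j(e)}h_i\,x_{e_i}=y_e\quad\text{for all }e. \tag{3}$$
*Then $x_e=\sum_{b\le e}\alpha_{e,b}\,y_b$, where the coefficients depend only on the update sequence and the cut, and $\sum_b|\alpha_{e,b}|\le A$.*

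*Proof.* Fix $e$. Number the steps of the game, and let $t$ be the Retire step for $e$. For $\tau\le t$, let $G_\tau(s)$ be the probability that a stone placed at location $s$ after step $\tau$ is in the bag after step $t$. Write $g_\tau=G_\tau(\text{bag})$. If step $\tau$ inserts $b$, define
$$\delta_b=g_{\tau-1}-g_\tau=\pi_b\big(G_\tau(b)-g_\tau\big).$$

We first solve (3) in terms of the $\delta_b$. Let $w_\tau$ be the following signed measure on locations after step $\tau$. A live edge $a$ of rank $i$ has mass $ph_ix_a$, and the bag has whatever mass makes the total zero. Thus $w_0=0$.

In a Retire or Delete step, $w_\tau$ is the image of $w_{\tau-1}$ under the stone's transition matrix. For Delete steps, this uses $h_{i-1}=(1-\epsilon p)h_i$. So these steps do not change $\langle w_\tau,G_\tau\rangle$.

If step $\tau$ inserts $b$, then (3) for $b$ reads $f_dx_b=w_{\tau-1}(\text{bag})+y_b$. The new edge therefore has mass $\pi_b(w_{\tau-1}(\text{bag})+y_b)$. In other words, $w_\tau$ is the image of $w_{\tau-1}$, with an extra mass $\pi_by_b$ moved from the bag to $b$. This adds $\delta_by_b$ to $\langle w_\tau,G_\tau\rangle$.

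Since $\langle w_t,G_t\rangle=w_t(\text{bag})$, we conclude that
$$x_e=\frac1{f_d}\Big(y_e+\sum_{b<e}\delta_b\,y_b\Big). \tag{4}$$

To bound $\sum_b|\delta_b|$, run two independent stones $s_\tau$ and $s'_\tau$. Then $M_\tau=G_\tau(s_\tau)-G_\tau(s'_\tau)$ is a martingale, so $|M_\tau|$ is a submartingale. Also $\mathbb E|M_t|\le1/2$, because $M_t$ is a difference of two i.i.d. indicators.

Suppose step $\tau$ inserts $b$. By Lemma 4, both stones are in the bag beforehand with probability at least $\epsilon^4$. In that case $M_{\tau-1}=0$, and the conditional expectation of $|M_\tau|$ is
$$2\pi_b(1-\pi_b)\,|G_\tau(b)-g_\tau|\ \ge\ |\delta_b|,$$
since $\pi_b\le p/\epsilon\le1/2$. So this step raises $\mathbb E|M_\tau|$ by at least $\epsilon^4|\delta_b|$. It follows that $\sum_b|\delta_b|\le\epsilon^{-4}/2$. By (4), the coefficients have absolute sum at most $(1+\epsilon^{-4}/2)/\epsilon\le A$. ∎

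#### 2.2.2 Relating the stone game to the weights

Let $H_{u,e}(e_i)=h_i$ for $i\le j$, and let $H_{u,e}(a)=0$ for all other edges $a$. The right side of (2) is then $1-\xi_{u,e}$, where
$$\xi_{u,e}=\sum_aH_{u,e}(a)\,D_a .$$

**Lemma 6.** *The following hold.*

1. *The coefficients $H_{u,e}(a)$ are predictable, lie in $[0,1]$, and vanish for $a\notin S_u(e)$.*
2. *We always have $\sum_aH_{u,e}(a)|D_a|\le B$.*
3. *For fixed $a$, as $e$ runs through the edges at $u$ in order, $H_{u,e}(a)$ has total variation at most $2$.*
4. *There are non-random coefficients with $z_{u,e}=1-\sum_b\alpha^u_{e,b}\,\xi_{u,b}$ and $\sum_b|\alpha^u_{e,b}|\le A$.*

*Proof.* For (1), the position $i$ of $a$ in $S_u(e)$ is not random, because the adversary is oblivious. Moreover, $i\le j$ holds exactly when none of $e_1,\dots,e_{i-1}$ is marked.

For (2), at most one of $e_1,\dots,e_j$ is marked, and their probabilities sum to at most $K^2$.

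For (3), the coefficient is zero until $a$ is present and no older marked edge remains. From then on it is nonincreasing, since the rank of $a$ can only fall, and it is zero once $a$ is deleted.

For (4), we have $f_d+p\sum_{i\le d}h_i=1$ by (1). So (2) is the system (3) with $j\equiv0$, $x_e=z_{u,e}-1$ and $y_e=-\xi_{u,e}$. Now apply Lemma 5. ∎

In particular, $\mathbb E[z_{u,e}]=1$ and $|z_{u,e}|\le1+AB$. This is true whether or not weights are ever clipped in Step 2.

#### 2.2.3 The neighbors average out

The martingales of different vertices share few coins, so we expect them to behave almost independently. The next lemma makes this precise. Its proof uses parts 1–3 of Lemma 6 and standard tail bounds, and appears in Appendix A.

**Lemma 7.** *Let $\theta=\epsilon^{16}/4$. Fix distinct vertices $u,v_1,\dots,v_k$ with $k\le\Delta$. For each $i$, fix an edge $b_i$ at $u$, an edge $b_i'$ at $v_i$, and a number $\sigma_i\in[-1,1]$. Let $U_i=\xi_{u,b_i}$ and $V_i=\sigma_i\xi_{v_i,b'_i}$. Except with probability $\exp(-\Omega(\epsilon^{96}\Delta))$,*
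$$\Big|\sum_iV_i\Big|\le\theta\Delta\qquad\text{and}\qquad\Big|\sum_iU_iV_i\Big|\le\theta\Delta .$$

For an edge $e$ at $u$ and an integer $k\le d$, write $e_i=\{u,v_i\}$ and define
$$\Gamma(u,e,k)=\sum_{i\le k}h_i\,z_{u,e_i}\,(z_{v_i,e_i}-1).$$
Let $\mathcal E$ be the event that $|\Gamma(u,e,k)|\le\epsilon^6\Delta$ for all $u$, $e$ and $k$.

**Lemma 8.** $\Pr[\mathcal E]\ge1-\epsilon^{16}$.

*Proof.* Fix $u,e,k$ and write $\Gamma=\Gamma(u,e,k)$. The $v_i$ are distinct because the graph is simple. By Lemma 6(4), we can write
$$z_{u,e_i}-1=A\,\mathbb E'[\rho_i\,\xi_{u,b_i}],\qquad h_i(z_{v_i,e_i}-1)=A\,\mathbb E'[\sigma_i\,\xi_{v_i,b'_i}].$$
Here $\mathbb E'$ averages over auxiliary random pairs $(b_i,\rho_i)$ and $(b'_i,\sigma_i)$, which are independent of each other and of the algorithm. Each edge is sampled in proportion to the absolute value of its coefficient, and $\rho_i,\sigma_i\in[-1,1]$ absorb the signs and scaling. Then $\Gamma=\mathbb E'[\Gamma']$, where
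$$\Gamma'=A\sum_i\sigma_i\xi_{v_i,b_i'}+A^2\sum_i\rho_i\sigma_i\,\xi_{u,b_i}\,\xi_{v_i,b'_i}.$$

We always have $|\Gamma'|\le2A^2B^2\Delta$. For each fixed auxiliary outcome, two applications of Lemma 7 give $|\Gamma'|\le2A^2\theta\Delta=\epsilon^6\Delta/2$, except with probability $q=\exp(-\Omega(\epsilon^{96}\Delta))$. By Jensen's inequality,
$$\mathbb E\big[(|\Gamma|-\epsilon^6\Delta/2)_+\big]\le2A^2B^2\Delta\,q .$$
Markov's inequality now gives $\Pr[|\Gamma|>\epsilon^6\Delta]=O(\epsilon^{-20}q)$.

There are at most $2T^2$ triples $(u,e,k)$, and $q\le T^{-\Omega(\epsilon^{-3})}$. For small $\epsilon$, a union bound completes the proof. ∎

**Lemma 9 (Tracking).** *If $\mathcal E$ occurs, then $|z_{u,e}-z^*_{u,e}|\le\epsilon$ for all $u$ and $e$. In particular, every weight lies in $[0,K]$, so no weight is clipped.*

*Proof.* The second claim follows from the first, since $\epsilon\le z^*_{u,e}\le1/\epsilon$.

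We prove the first by induction on $e$. By the inductive hypothesis, every earlier edge $a=\{u,v\}$ has $P_a=pz_{u,a}z_{v,a}$. Hence, for every $b\le e$ at $u$, the right side of Lemma 3 equals $p\,\Gamma(u,b,j(b))$, which is at most $\epsilon^6$ in absolute value. Apply Lemma 5 with the cut that this execution produces. It gives $|z_{u,e}-z^*_{u,e}|\le A\epsilon^6=\epsilon$. ∎

**Proof of Theorem 2.** Fix $e=\{u,v\}$, and abbreviate its weights to $z_u$ and $z_v$. Let $Q$ be the probability that $e$ is matched, conditioned on the earlier coins. Thus $Q=P_e$ if both endpoints are free, and $Q=0$ otherwise.

On $\mathcal E$ we have
$$Q\ \ge\ p\,(z_uz_v-2\epsilon z_u-2\epsilon z_v).$$
Indeed, by Lemma 9 both weights are nonnegative and unclipped, and a busy endpoint has weight at most $2\epsilon$. Outside $\mathcal E$, the right side is at most $p\cdot O(A^2B^2)=p\cdot O(\epsilon^{-14})$. By Lemma 8,
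$$\mathbb E[Q]\ge p\,\big(\mathbb E[z_uz_v]-4\epsilon-O(\epsilon^2)\big).$$

Martingale increments are orthogonal, so for any edges $b$ at $u$ and $b'$ at $v$,
$$\mathbb E[\xi_{u,b}\,\xi_{v,b'}]=\sum_a\mathbb E\big[H_{u,b}(a)H_{v,b'}(a)D_a^2\big].$$
A nonzero term requires $a\in S_u(b)$ to join $u$ and $v$, and there is at most one such edge. So the sum lies in $[0,B/\Delta]$. By Lemma 6(4), $\mathbb E[z_uz_v]\ge1-A^2B/\Delta\ge1-\epsilon^2$. Therefore
$$\mathbb E[Q]\ge p(1-5\epsilon)\ge(1-6\epsilon)/\Delta. \qquad∎$$

## 3 From Matchings to Colorings

As in [CPW19], we run one matching algorithm per color and pass the unmatched edges along. Each copy faces an oblivious adversary, because its input depends only on the coins of earlier copies.

**Proof of Theorem 1.** Let $\epsilon=(\ln T/\Delta)^{1/100}$. If $\epsilon$ exceeds a small constant, or if $T<\Delta$, then Greedy already meets the bound. Otherwise, define
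$$\Delta_c=(1+2\epsilon)\Delta-(1-7\epsilon)(c-1),$$
and let $C$ be the largest integer with $\Delta_C\ge\epsilon\Delta$. Then $C=(1+O(\epsilon))\Delta$, and $\Delta_c\ge\epsilon^{-99}\ln T$ for all $c\le C$.

Run independent copies $1,\dots,C$ of ModulatedMatch, where copy $c$ uses the degree bound $\Delta_c$. A new edge is inserted into copies $1,2,\dots$ until some copy $c$ matches it, and it then receives color $c$. If no copy matches it, it is colored by Greedy with colors above $C$; we call this stage $C+1$. A deletion is passed to every stage that received the edge. A copy whose degree bound is violated stops matching edges. The coloring is always proper, and no color ever changes.

Call stage $c$ *safe* if its input has maximum degree at most $\Delta_c$ at all times. If stage $C+1$ is safe, then we use at most $C+2\epsilon\Delta=\Delta+O(\epsilon\Delta)$ colors. So it suffices to show that, w.h.p., every stage is safe.

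A *star* is the set of edges present at a vertex just after an insertion there. There are at most $2T$ stars. Fix one, and let $d_c$ be the number of its edges that reach stage $c$. For $c\le C$, let $I_c$ be the indicator that at least one of the following holds:

- stage $c$ is unsafe;
- $d_c<(1-\epsilon)\Delta_c$;
- copy $c$ matches an edge of the star.

Condition on all the coins of copies $1,\dots,c-1$. This determines the first two events. Copy $c$ matches at most one edge of the star, so Theorem 2 shows that $I_c=1$ with conditional probability at least $(1-\epsilon)(1-6\epsilon)\ge1-7\epsilon$.

Suppose $c$ is the first unsafe stage, and take a star with $d_c>\Delta_c$. Since $d_1\le\Delta<(1-\epsilon)\Delta_1$, there is a largest $b<c$ with $d_b<(1-\epsilon)\Delta_b$. For $b<\ell<c$ we have $I_\ell=d_\ell-d_{\ell+1}$. Hence
$$\sum_{b<\ell<c}I_\ell=d_{b+1}-d_c<(1-\epsilon)\Delta_b-\Delta_c\le(1-7\epsilon)(c-b-1)+1-\epsilon^2\Delta .$$
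For a fixed star and fixed $b$ and $c$, Azuma's inequality shows that the sum is this small with probability at most $\exp(-\Omega(\epsilon^4\Delta))=T^{-\Omega(\epsilon^{-96})}$. A union bound over the $O(T^3)$ choices completes the proof. ∎

## 4 An Impossibility Result for Very Long Sequences

The first half of the next proposition is essentially the lower bound of [HRWW02]. We include a proof because the second half follows from it.

**Proposition 10.** *Let $\Delta\ge2$, and consider any algorithm that never recolors. An adaptive adversary can force it to use a color outside $\{1,\dots,2\Delta-2\}$ within $O(\Delta^3)$ updates. An oblivious adversary can do so with probability at least $1/2$ within $2^{O(\Delta^2\log\Delta)}$ updates. Both use $O(\Delta^2)$ vertices.*

*Proof.* Call the colors $1,\dots,\Delta-1$ *low*, and fix $\Delta$ *hub* vertices. In each round, the adversary joins a fresh vertex to every hub, keeps one of the new edges, and deletes the others. The kept edge must go to an *eligible* hub, meaning one with fewer than $\Delta-1$ kept edges. So degrees never exceed $\Delta$.

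Suppose that all kept edges are low and that the algorithm stays within $2\Delta-2$ colors. The $\Delta$ new edges have distinct colors, so one of them is low, and its hub must be eligible. The adaptive adversary keeps that edge. After $\Delta(\Delta-1)$ rounds no hub is eligible, so the algorithm fails in the next round.

The oblivious adversary instead picks a random eligible hub in each round. This succeeds with probability at least $\Delta^{-\Delta^2}$. It deletes all edges and tries again, $\Delta^{\Delta^2}$ times in total. ∎

## 5 Generalizations

**Multigraphs and Clos networks.** Parallel edges can be separated using the original stone game of [BK22].

**Theorem 11.** *Suppose that up to $\mu$ parallel edges may be present at a time, where $\mu$ is known. Then $\Delta+O(\Delta^{0.99}(\mu\log T)^{0.01})$ colors suffice w.h.p. in $T$, without recoloring.*

*Proof.* Let $\Delta'=\Delta/\mu$. If $\Delta'<\ln T$ or $T<\Delta$, use Greedy. Otherwise, give each pair of vertices its own bag of stones labeled $1,\dots,\mu$. An inserted edge draws a random stone from its pair's bag, and returns it when deleted. The edges with a given label form a simple graph.

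By symmetry, the stones in use for a pair at a given time are a uniformly random subset of their size. Different pairs are independent. So the degree of a vertex within one label is a sum of independent indicators, with mean at most $\Delta'$. By Chernoff and union bounds, w.h.p. all these degrees stay below $\Delta'+O(\sqrt{\Delta'\log T})$.

Apply Theorem 1 to each label with a separate palette, and switch to Greedy on fresh colors if a degree or palette bound fails. W.h.p. the number of colors is $\mu\big(\Delta'+O(\Delta'^{\,0.99}\log^{0.01}T)\big)$. ∎

Consider a three-stage Clos network with $\Delta$ terminals per outer switch, where at most $o(\Delta/\log T)$ simultaneous calls join any one pair of outer switches. By Theorem 11, $(1+o(1))\Delta$ middle switches serve any oblivious sequence of $T$ requests, w.h.p., with no blocking and no rearrangement.

**Unbounded sequences.** For a constant $\lambda>2$, we may restart the algorithm after every $n^\lambda$ updates by reinserting the current graph. This costs $O(n^{2-\lambda})$ amortized recourse. At any given moment, w.h.p. in $n$, the coloring uses $\Delta+O(\Delta^{0.99}\log^{0.01}n)$ colors. Proposition 10 does not rule out the same per-moment guarantee with no restarts, and we leave this open.

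## Appendix A: Proof of Lemma 7

We use two tail bounds. Both rely only on $P_a\le B/\Delta$.

**(a)** Suppose the $J_a$ are predictable, with $|J_a|\le M$ and $\sum_a|J_a|\le N\Delta^2$ for some $N\ge1$. Then, for $0<\eta\le1$,
$$\Pr\Big[\Big|\sum_aJ_aD_a\Big|\ge\eta\Delta\Big]\le2\exp\Big(-\frac{\eta^2\Delta}{3BMN}\Big).$$
This follows from Freedman's inequality [Fre75]: a martingale with increments at most $M$ in absolute value and total conditional variance at most $W$ deviates by $x$ with probability at most $2\exp(-x^2/(2W+2Mx))$. Here we may take $W=BMN\Delta$.

**(b)** If $R$ is a fixed set of at most $\Delta^2/m$ edges, then $\sum_{a\in R}|D_a|\le4B\Delta/m$ except with probability $e^{-B\Delta/m}$.

To see this, let $\nu=B\Delta/m$. Successive conditioning gives $\mathbb E[\exp(\sum_RX_a)]\le e^{(e-1)\nu}$. So $\sum_RX_a\le3\nu$ except with probability $e^{-\nu}$, while $\sum_RP_a\le\nu$ always.

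**The linear sum.** Fix $s\in[-1,1]^k$. In $\sum_is_iV_i$, the coefficient of $D_a$ has at most two nonzero terms, because the $v_i$ are distinct. The coefficients have absolute sum at most $\Delta^2$. So (a) gives
$$\Pr\Big[\Big|\sum_is_iV_i\Big|\ge\eta\Delta\Big]\le2\exp\Big(-\frac{\eta^2\Delta}{6B}\Big). \tag{5}$$
Taking all $s_i=1$ and $\eta=\theta$ proves the first claim.

**Splitting the bilinear sum.** Reorder the indices so that $b_1\le\dots\le b_k$, and set
$$r=\lceil192B^3/\theta^2\rceil,\qquad m=32rB^2/\theta .$$
Then $m=O(B^5/\theta^3)=O(\epsilon^{-58})$, so $m\le\Delta$.

Call an edge *long* if it lies in $S_u(b_i)$ for more than $m$ indices $i$, and *short* otherwise. This classification is not random, and there are at most $\Delta^2/m$ long edges. Write $U_i=U_i^{\rm long}+U_i^{\rm short}$ by splitting the sum that defines $\xi_{u,b_i}$. By Lemma 6(2), every sub-sum of $U_i$ or of $V_i$ is at most $B$ in absolute value.

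We bound $|\sum_iU_iV_i|$ by four terms, each at most $\theta\Delta/4$.

**Long edges.** Divide the indices into at most $\lceil\Delta/r\rceil$ consecutive blocks $I$ of length at most $r$. Comparing $U_i^{\rm long}$ with its value at the start of its block gives
$$\Big|\sum_iU^{\rm long}_iV_i\Big|\le B\sum_I\Big|\sum_{i\in I}V_i\Big|+rB\sum_{i<k}\big|U^{\rm long}_{i+1}-U^{\rm long}_i\big|.$$

For the first term, apply (5) with $\eta=\theta/(4B)$ to every sign vector that is constant on blocks. The term is at most $\theta\Delta/4$, except with probability
$$2^{\lceil\Delta/r\rceil}\cdot2\exp\Big(-\frac{\theta^2\Delta}{96B^3}\Big)\le4\exp\Big(-\frac{\theta^2\Delta}{192B^3}\Big).$$

By Lemma 6(3), the second term is at most $2rB\sum_{a\text{ long}}|D_a|$. By (b), this is at most $8rB^2\Delta/m=\theta\Delta/4$, except with probability $e^{-B\Delta/m}$.

**Short edges.** Write $U_i^{\rm short}=\sum_a\beta_i(a)D_a$ and $V_i=\sum_a\gamma_i(a)D_a$. Expanding the products,
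$$\sum_iU_i^{\rm short}V_i=\sum_aJ_aD_a+\sum_a\sum_i\beta_i(a)\gamma_i(a)D_a^2,$$
where
$$J_a=\sum_i\Big(\gamma_i(a)\sum_{a'<a}\beta_i(a')D_{a'}+\beta_i(a)\sum_{a'<a}\gamma_i(a')D_{a'}\Big)$$
is predictable.

For each $a$, at most two of the $\gamma_i(a)$ and at most $m$ of the $\beta_i(a)$ are nonzero. Hence $|J_a|\le(m+2)B\le2mB$. Also $\sum_a|J_a|\le2B\Delta^2$. By (a), $|\sum_aJ_aD_a|\le\theta\Delta/4$, except with probability $2\exp(-\theta^2\Delta/(192mB^3))$.

Finally, $\beta_i(a)\gamma_i(a)\ne0$ requires that $a\in S_u(b_i)$ and that $a$ joins $u$ to $v_i$. There is at most one such edge for each $i$, and different indices give different edges. So the diagonal sum is at most $\sum_{a\in R}|D_a|$ in absolute value, for a fixed set $R$ of at most $\Delta\le\Delta^2/m$ edges. By (b), this is at most $4B\Delta/m\le\theta\Delta/4$, except with probability $e^{-B\Delta/m}$.

Every exponent above is $\Omega(\theta^5\Delta/B^8)=\Omega(\epsilon^{96}\Delta)$. Since $\epsilon^{96}\Delta\ge\epsilon^{-3}$, the constant factors can be absorbed, and the lemma follows. ∎
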